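\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\LL{{\mathbb L}}
\def\O{{\mathcal O}}
\def\C{{\mathcal C}}
\def\L{{\mathcal L}}
\def\X{{\mathcal X}}
\def\m{{\mathfrak m}}
\def\rr{{\mathfrak r}}
\def\dsing#1{{\mathbf D}_{Sg}(#1)}
\def\dt{DB}
\def\lto{\longrightarrow}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\ord{\operatorname{ord}}
\def\ini{\operatorname{in}}
\def\id{\operatorname{id}}
\def\eps{\varepsilon}

\title{Triangulated categories of singularities and vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The purpose of this paper is to show that the triangulated category of
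singularities of an isolated hypersurface singularity, taken without any
enhancement, determines the number of its vanishing cycles, their complex
monodromy and their Hodge numbers.

The category $\dsing{X}$ is the quotient of the bounded derived category of
coherent sheaves by the perfect complexes (\cite{Bu}, \cite{Or}). Orlov
proposed it as an invariant of the singularities of $X$ and proved that for a
fibre of a superpotential it is the category of B-branes. The paper \cite{Or}
begins by opposing this algebraic category to the symplectic one built from
vanishing cycles \cite{Se1}. It is natural to ask how much of a singularity,
and in particular how much of its vanishing cycles, the algebraic category
remembers.

With a differential graded enhancement the answer is known. Dyckerhoff
\cite{Dy} showed that the Hochschild cohomology of the $\ZZ/2$-graded category
of matrix factorizations is the Milnor algebra. Hua and Keller \cite{HK}
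recovered the Tjurina algebra from the $\ZZ$-graded enhancement. Kalck \cite{Ka}
deduced that an isolated hypersurface singularity is determined by its dg
category up to Kn\"orrer periodicity. These arguments use Hochschild
cohomology, and an exact equivalence is not known to act on it. The invariants
established for the triangulated category itself are coarse. It detects
whether a complete local ring is an isolated hypersurface singularity
\cite{Ka}. For complete intersections it detects the codimension \cite{Pu} and
the singular locus as a topological space \cite{Ma}. As far as we know, even
the invariance of the Milnor number has not been proved.

We recover from the triangulated category the behaviour of the function on
formal arcs. Let $f$ and $f'$ be complex power series of multiplicity at least
three with isolated critical points. Suppose that there is a $\CC$-linear exact
equivalence between their categories of singularities. We prove that $f$ and
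$f'$ depend on the same number of variables. Moreover, after a linear change of
coordinates there are a constant $\lambda\ne0$ and a bijection $\rho$ of the
set of arcs through the origin such that
$$
\ini\bigl(\rho(a)-\rho(b)\bigr)=\ini(a-b),\qquad
\ini f'(\rho(a))=\lambda\,\ini f(a)
$$
for all arcs $a,b$, where $\ini$ denotes the initial term of a series in $t$.
Singularities of multiplicity two reduce to this case, and the parity of the
dimension is preserved (Theorem \ref{main}).

It follows that $f$ and $f'$ have the same motivic zeta function in the sense
of Denef and Loeser. Hence they have the same Milnor number, the same Jordan
form of the monodromy and the same Steenbrink spectrum. Their tangent cones are
isomorphic too (Corollary \ref{inv}). The statement about parity answers the
triangulated version of a question of Keller and Shinder, whose dg version was
settled in \cite{Ka}. We do not claim that $f$ and $f'$ are isomorphic, and we
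do not prove that they are topologically equivalent.

The idea is that an arc defines a deformation of the residue field $k$. An
exact functor has no reason to respect deformation theory. However, a
deformation over $\CC[t]/t^j$ is only a chain of objects and maps, and such a
chain can be transported. We show that the transport preserves the
obstructions and the leading term of the difference of two deformations
(Section \ref{two}). There remain two difficulties. The category is
$2$-periodic, so $k$ has many deformations that do not come from arcs. Also,
the image of $k$ is not known in advance to be the residue field. We deal with
both by Kontsevich's formality theorem (Section \ref{three}). In particular we
prove that every exact equivalence takes $k$ to $k$ or $k[1]$ (Theorem
\ref{point}).

The use of formality to describe $A_\infty$-structures on an exterior algebra
is due to Seidel \cite{Se2} and Efimov \cite{Ef}. Bijections that preserve
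initial terms of differences were introduced by Halupczok \cite{Ha} under the
name of risometries. Bradley-Williams and Halupczok \cite{BH} proved that they
preserve motivic measure. We need an equivariant form of this fact and give a
direct proof of it.

\section{Matrix factorizations and arcs}

\subsection{Matrix factorizations}
Let $S=\CC[[x_1,\dots,x_n]]$, with maximal ideal $\m$ and residue field $k$.
Let $f\in\m^2$ have an isolated critical point. A {\sf matrix factorization} is
a free $\ZZ/2$-graded $S$-module $E$ of finite rank with an odd endomorphism
$D$ such that $D^2=f$. Factorizations form a $\ZZ/2$-graded dg category, and we
denote its homotopy category by $\dt(f)$. We write $H(E,F)$ for the cohomology
of $\Hom(E,F)$ in both parities. All functors are $\CC$-linear.

We use the following facts (\cite{Bu}, \cite{Ei}, \cite{Kn}, \cite{Or},
\cite{Dy}). The category $\dt(f)$ is equivalent to $\dsing{S/f}$. It is
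Hom-finite and Krull--Schmidt, and $k$ generates it as a thick subcategory.
There is an exact equivalence $\dt(f)\simeq\dt(f+z_1^2+z_2^2)$. Every object is
isomorphic to a {\sf reduced} one, for which $D\equiv0\bmod\m$. A homotopy
equivalence between reduced objects is an isomorphism of modules. For a finite
$S/f$-module $M$, the morphisms from $E$ to $M$ in $\dsing{S/f}$ are computed
by the complex $\Hom_S(E,M)$.

Let $N$ be a commutative $S$-algebra, finite and free over $S$. Suppose that
$f=\sum a_ib_i$ in $N$, where the $a_i$ form a regular sequence. Then the
module $N/(a_1,a_2,\dots)$ is represented by the {\sf Koszul factorization}
\begin{equation}\label{kos}
\Bigl(N\otimes\Lambda(e_1,e_2,\dots),\quad
\sum a_i\,\partial/\partial e_i+\sum b_ie_i\Bigr).
\end{equation}

By the splitting lemma, in suitable coordinates $f$ is the sum of a
nondegenerate quadratic form and a series $f_0$ of order at least three in the
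remaining variables. We call $f_0$ the {\sf residual part} of $f$. It may
depend on no variables; then $\dt(f_0)$ is the category of finite-dimensional
super vector spaces.

For a closed odd map $\varphi:E\to N$ of factorizations, denote by
$E\oplus_\varphi N$ the module $E\oplus N$ with the operator
$(y,z)\mapsto(Dy,\varphi y+Dz)$. We fix the signs so that the triangle
$$
N\lto E\oplus_\varphi N\lto E\stackrel{\varphi}{\lto}N[1]
$$
is exact. The projection onto $E$ is split as a map of modules. Therefore, for
a morphism to $E\oplus_\varphi N$, any representative of its first component
lifts to a representative of the morphism. In particular, a morphism
$E\oplus_\varphi N\to E'\oplus_{\varphi'}N'$ that covers the class of a closed
map $w:E\to E'$ has a representative
\begin{equation}\label{matrix}
(y,z)\mapsto(wy,\;by+az),\qquad\text{where $a$ is closed and}\quad
\varphi'w=a\varphi+bD-Db .
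\end{equation}

An exact equivalence $\Phi:\dt(f)\to\dt(f')$ acts on morphisms of both
parities. The isomorphism $\Phi\circ[2]\cong[2]\circ\Phi$ is an automorphism
$u$ of $\Phi$ compatible with the shift, and
\begin{equation}\label{unit}
\Phi(a)\Phi(b)=u\,\Phi(ab)\qquad\text{for odd $a$ and $b$.}
\end{equation}

\begin{lemma}\label{square}
If $\dt(f)\simeq\dt(f')$, then $\dt(f+z^2)\simeq\dt(f'+z^2)$.
\end{lemma}
\begin{proof}
Let $\C$ be the dg category of factorizations of $f$ with a closed odd
endomorphism $c$ such that $c^2=1$. Consider the functor
$(E,D,c)\mapsto(E[[z]],D+zc)$. The operator $[c,-]$ on $\Hom(E,F)$ is
contracted by $a\mapsto ca/2$. Hence the inclusion of its kernel in
$\Hom(E[[z]],F[[z]])$ is a quasi-isomorphism, and the functor
$H^0\C\to\dt(f+z^2)$ is fully faithful. The category $H^0\C$ is Krull--Schmidt
because $S$ is complete. So the image is thick. It contains $k$, and the
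functor is an equivalence.

The Clifford algebra $\CC[c]/(c^2-1)$ is separable, so every object of $\C$ is
functorially a summand of the free module on its underlying factorization. It
follows, as in \cite{Ba}, that $H^0\C$ is the category of pairs $(E,c)$ with
$c\in H(E,E)$ odd and $c^2=1$. It also follows that a triangle of pairs is
exact if and only if it is exact in $\dt(f)$.

On an indecomposable object $u$ is a scalar plus a nilpotent. These scalars
agree for two objects joined by a nonzero morphism of either parity. Since $k$
is a generator, they all agree. The binomial series therefore defines a natural
automorphism $u^{-1/2}$ compatible with the shift. By (\ref{unit}) the rule
$(E,c)\mapsto(\Phi E,u^{-1/2}\Phi(c))$ is an exact equivalence of the
categories of pairs.
\end{proof}

\subsection{Arcs and initial terms}\label{arcs}
Put $\O=\CC[[t]]$ and $V=\CC^n$. Let $\L=tV[[t]]$ be the set of {\sf arcs}. For
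a series $a$ in $t$ we write $[a]_j$ for the coefficient of $t^j$ and $\ini a$
for the nonzero term of lowest order, with $\ini0=0$.

A {\sf ball of level} $c\ge1$ is a set $B=\gamma+t^cV[[t]]\subset\L$. Its
{\sf children} are the balls $B_v=\gamma+vt^c+t^{c+1}V[[t]]$ for $v\in V$. They
form an affine space over $V$.

\begin{definition}
A {\sf risometry} is a bijection $\rho:\L\to\L$ such that
$\ini(\rho(a)-\rho(b))=\ini(a-b)$ for all $a,b$. Two formal functions $f,g$ on
$V$ are {\sf risometric} if there is a risometry $\rho$ with
$\ini g(\rho(a))=\ini f(a)$ for all $a\in\L$.
\end{definition}

Equivalently, a risometry takes balls to balls of the same level and acts on
the children of each ball by a translation.

Let $f$ be any formal function of order at least three. Its Hessian vanishes at
the origin, so for $y\in V[[t]]$
\begin{equation}\label{taylor}
f(\gamma+t^cy)\equiv f(\gamma)+t^c\,df(\gamma)y \bmod t^{2c+1},\qquad
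df(\gamma+t^cy)\equiv df(\gamma)\bmod t^{c+1}.
\end{equation}
We call a ball $B$ of level $c$ {\sf critical} if $f\equiv0\bmod t^{2c}$ on
$B$. This means that $f(\gamma)\equiv0\bmod t^{2c}$ and
$df(\gamma)\equiv0\bmod t^c$. The ball $\L$ is critical. For a critical ball
$$
\ell_B(v)=[f(\gamma+vt^c)]_{2c}
$$
is an affine function on the set of children. If $\ell_B$ is identically zero,
then $[f]_{2c+1}$ is constant on each child, and the child is critical exactly
when this constant vanishes. All critical balls other than $\L$ arise in this
way. The infinite decreasing chains of critical balls correspond to the arcs
with $df(\gamma)=0$.

Recall the motivic zeta function \cite{DL1}, \cite{DL2}. Let $\X_j(f)$ be the
variety of arcs modulo $t^{j+1}$ with $f(\gamma)\equiv t^j$. The group $\mu_j$
acts on it by rescaling $t$. Then
$$
Z_f(T)=\sum_{j\ge1}[\X_j(f)]\,\LL^{-nj}T^j ,
$$
with coefficients in the equivariant Grothendieck ring of varieties localized
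at the class $\LL$ of the affine line. Clearly $Z_{\lambda f}=Z_f$ for
$\lambda\in\CC^*$.

\begin{proposition}\label{zeta}
If $f$ and $g$ are risometric, then $Z_f=Z_g$.
\end{proposition}
\begin{proof}
The risometry is only a map of sets, and we replace it by a constructible one.
Fix $j$. Take two copies of the tree of balls of level at most $j+1$. Label the
balls of level $j+1$ by $\ini f\bmod t^{j+1}$ in the first copy and by
$\ini g\bmod t^{j+1}$ in the second. Index the children of a ball of level $c$
by the coefficient of $t^c$.

We define an equivalence relation on the balls of both trees by descending
induction on the level. Balls of level $j+1$ are equivalent if their labels
agree. Two balls of a smaller level are equivalent if the set
$$
W(B,B')=\{w\in V\mid B_v\sim B'_{v+w}\text{ for all }v\}
$$
is nonempty. By Chevalley's theorem the relation and the sets $W(B,B')$ are
constructible. A nonempty $W(B,B')$ is a coset of the constructible subgroup
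$W(B,B)$ of $V$, so it is an affine subspace. Choose the lexicographically
first set of coordinates of $V$ that is a coordinate system on it. Let
$w(B,B')$ be the point of $W(B,B')$ where these coordinates vanish. This is a
constructible function. It is equivariant for the action of $\CC^*$ by
rescaling $t$.

By hypothesis the two roots are equivalent. The rule
$B_v\mapsto B'_{v+w(B,B')}$ now gives a constructible $\CC^*$-equivariant
bijection of the balls of level $j+1$ that preserves labels. It restricts to a
constructible $\mu_j$-equivariant bijection $\X_j(f)\to\X_j(g)$. In
characteristic zero this is an equivariant piecewise isomorphism.
\end{proof}

\subsection{Deformations of the residue field}
Let $(G,D)$ be a factorization of $f$. A {\sf deformation of order} $j$ is a
sum $\delta=\delta_1t+\dots+\delta_{j-1}t^{j-1}$ of odd endomorphisms with
$(D+\delta)^2\equiv f\bmod t^j$. Its {\sf obstruction} $o(\delta)\in H(G,G)$ is
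the class of $\sum_{0<i<j}\delta_{j-i}\delta_i$. It vanishes if and only if
$\delta$ extends to order $j+1$. Two extensions differ by $t^j$ times a closed
odd endomorphism.

For $i\le j$ we get factorizations $E_i=(G[t]/t^i,D+\delta)$ over $S$, with
$E_1=G$. There are closed maps
$$
q:E_{i+1}\lto E_i,\qquad m:E_i\lto E_{i+1},
$$
the projection and the multiplication by $t$. Put $p_i=q^{i-1}:E_i\to G$ and
$\iota_i=m^{i-1}:G\to E_i$. For $i<j$ we have exact triangles
\begin{equation}\label{tri}
G\stackrel{\iota_{i+1}}{\lto}E_{i+1}\stackrel{q}{\lto}E_i
\stackrel{\varphi_i}{\lto}G[1],\qquad
E_i\stackrel{m}{\lto}E_{i+1}\stackrel{p_{i+1}}{\lto}G
\stackrel{\sigma_i}{\lto}E_i[1],
\end{equation}
where $\varphi_i(t^ly)=\delta_{i-l}y$ and
$\sigma_i(y)=\sum_{l=1}^it^{l-1}\delta_ly$. They satisfy
\begin{equation}\label{rel}
\varphi_im=\varphi_{i-1},\qquad q\sigma_i=\sigma_{i-1},\qquad
o(\delta)=\varphi_{j-1}\sigma_{j-1}.
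\end{equation}

Now let $f\in\m^3$. Write $f(x)-f(y)=\sum(x_i-y_i)F_i(x,y)$ with
$F_i\in(x,y)^2$, and put
$$
D_y=\sum(x_i-y_i)\,\partial/\partial e_i+\sum F_i(x,y)\,e_i ,\qquad
D_y^2=f(x)-f(y).
$$
The factorization $K=(S\otimes\Lambda(e_1,\dots,e_n),D_0)$ represents $k$. The
operators $\vartheta_i=\partial D_y/\partial y_i|_{y=0}$ are closed and
anticommute up to homotopy. They are congruent to $-\partial/\partial e_i$
modulo $\m$. Since $H(K,K)$ has dimension $2^n$, it is the exterior algebra on
the $\vartheta_i$. For $v\in V$ put $\vartheta_v=\sum v_i\vartheta_i$.

If $\gamma$ is an arc with $f(\gamma)\equiv0\bmod t^j$, then $D_\gamma$ modulo
$t^j$ is a deformation of $K$ of order $j$. Its obstruction is the scalar
$-[f(\gamma)]_j$. Replacing $\gamma$ by $\gamma+vt^c$ adds $\vartheta_vt^c$ to
$D_\gamma$ modulo $t^{c+1}$. The objects $E_i$ can be zero in $\dt(f)$, so we
need to know when the maps above survive.

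\begin{lemma}\label{nonzero}
Let $f(\gamma)\equiv0\bmod t^j$. Then the following hold in $\dt(f)$.
\begin{itemize}
\item[1)] If $\ord\gamma<j$, then $\varphi_{j-1}\ne0$ and $\sigma_{j-1}\ne0$.
\item[2)] If $\ord f(\gamma)\ge j+\ord\gamma$, then $p_j\ne0$ and
$\iota_j\ne0$. This applies in particular if $\ord\gamma\ge j-1$.
\end{itemize}
\end{lemma}
\begin{proof}
The case $\gamma=0$ is clear. Let $\ini\gamma=vt^a$.

1) We have $E_a=K^{\oplus a}$. Hence $\varphi_a=\vartheta_vp_a$ and
$\sigma_a=\iota_a\vartheta_v$ are nonzero. Now apply (\ref{rel}).

2) By (\ref{kos}) the object $E_j$ represents $\O/t^j$, on which $S$ acts
through $\gamma$. The map $p_j$ represents the projection $\O/t^j\to k$. We may
assume that $\ord\gamma_1=a$. The ring $N=\O[[x_2,\dots,x_n]]$ is finite and
free over $S$ via $x_1\mapsto\gamma_1$, and in $N$
$$
f=\sum_{i\ge2}(x_i-\gamma_i)F_i(x,\gamma)+t^j\cdot\bigl(f(\gamma)/t^j\bigr).
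$$
The corresponding Koszul factorization $E$ also represents $\O/t^j$. The
cofactors $F_i(x,\gamma)$ and $f(\gamma)/t^j$ lie in $\m N$, so $D(1)\in\m E$.
Thus every exact element of $\Hom_S(E,k)$ vanishes on $1$. The projection does
not vanish on $1$, and so $p_j\ne0$. The inclusion $k\to\O/t^j$ is Matlis dual
to the projection. Matlis duality is, up to shift, the restriction of the
duality ${\mathbf R}\!\Hom(-,S/f)$ of $\dsing{S/f}$. Hence $\iota_j\ne0$. The
last assertion follows from $\ord f(\gamma)\ge3a$.
\end{proof}

\section{Deformations under exact equivalences}\label{two}

In this section $f\in\m^3$ and $\Phi:\dt(f)\to\dt(f')$ is an exact equivalence.
Let $G$ be a reduced factorization representing $\Phi K$. By (\ref{unit}) the
classes $\Phi\vartheta_i$ anticommute and have a nonzero product. Counting
dimensions, we see that $H(G,G)$ is the exterior algebra on these classes. We
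denote closed representatives of them again by $\vartheta_i$. Let
$\eps:H(G,G)\to\CC$ be the augmentation and $\rr$ its kernel. We will often use
that an element of $H(G,G)$ which annihilates a nonzero morphism lies in $\rr$.

The letters $E_i,\varphi_i,\sigma_i$ refer to the deformation of $K$ along an
arc $\gamma$. The same letters with primes refer to a deformation $\delta$ of
$G$.

\begin{definition}
Let $f(\gamma)\equiv0\bmod t^j$. A deformation $\delta$ of $G$ of order $j$
{\sf matches} $\gamma$ if there are isomorphisms $\Phi E_i\cong E'_i$ in
$\dt(f')$ for $i\le j$ which commute with all maps $q$ and $m$, and are the
identity for $i=1$.
\end{definition}

We identify $\Phi E_i$ with $E'_i$ by these isomorphisms. Then $\Phi$ also
preserves $p_i$, $\iota_i$ and the endomorphisms $t=mq$. Adding an exact
endomorphism to the last coefficient $\delta_{j-1}$ does not affect matching,
because it amounts to conjugation by an operator $1+bt^{j-1}$.

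Put $\lambda=-\eps(u)$, where $u$ is the automorphism of $G$ from (\ref{unit}).

\begin{lemma}\label{obs}
If a deformation $\delta$ of order $j$ matches $\gamma$, then
$o(\delta)=[f(\gamma)]_j\cdot e$ for some $e\in H(G,G)$ with $\eps(e)=\lambda$.
\end{lemma}
\begin{proof}
Complete the given isomorphisms to isomorphisms of the triangles (\ref{tri}).
For $i<j$ we obtain automorphisms $a_i,b_i$ of $G$ such that
$$
\iota_{i+1}a_i=\iota_{i+1},\quad \varphi'_i=a_i\Phi\varphi_i,\qquad
b_ip_{i+1}=p_{i+1},\quad \sigma'_ib_i=\Phi\sigma_i .
$$
We claim that $\eps(a_i)=\eps(b_i)=1$. If $\ord\gamma\ge i$, this holds because
$\iota_{i+1}$ and $p_{i+1}$ are nonzero by Lemma \ref{nonzero}. If
$\ord\gamma<i$, then (\ref{rel}) gives
$$
(a_i-a_{i-1})\Phi\varphi_{i-1}=0,\qquad \sigma'_{i-1}(b_i-b_{i-1})=0 .
$$
Here $\Phi\varphi_{i-1}$ and $\sigma'_{i-1}$ are nonzero by the same lemma, and
the claim follows by induction. Finally, by (\ref{unit}) and (\ref{rel}),
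$$
o(\delta)=a_{j-1}\,u\,\Phi(\varphi_{j-1}\sigma_{j-1})\,b_{j-1}^{-1}
=-[f(\gamma)]_j\;a_{j-1}\,u\,b_{j-1}^{-1}.\qedhere
$$
\end{proof}

\begin{lemma}\label{ext}
Let a deformation $\delta$ of order $j$ match $\gamma$, and let
$f(\gamma)\equiv0\bmod t^{j+1}$. Then $\delta$ has an extension of order $j+1$
which matches $\gamma$.
\end{lemma}
\begin{proof}
Let $\varphi:E'_j\to G$ represent $\Phi\varphi_j$. We can identify
$\Phi E_{j+1}$ with $F=E'_j\oplus_\varphi G$ so that $\Phi\iota_{j+1}$ is the
inclusion $\iota$ and $\Phi q$ is the projection. Since $qm=t$, the morphism
$\Phi m$ has a representative $(t,h):E'_j\to F$. It is closed, that is,
\begin{equation}\label{pair}
\varphi t=hD-Dh .
\end{equation}
As $t\iota_j=0$, the endomorphism $e=h\iota_j$ of $G$ is closed.

We show that $e$ is invertible. The relation $m\iota_j=\iota_{j+1}$ gives
$\iota e=\iota$ in $\dt(f')$. So $\eps(e)=1$ if $\iota_{j+1}\ne0$. Otherwise
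$\ord\gamma<j$ and $\varphi_{j-1}\ne0$ by Lemma \ref{nonzero}. Let
$s:E'_{j-1}\to E'_j$ be the section of modules $t^ly\mapsto t^ly$. Then $ts=m$
and $Ds-sD=\iota_j\varphi'_{j-1}$. Composing (\ref{pair}) with $s$, we get
$\varphi m=e\varphi'_{j-1}$ in $\dt(f')$. On the other hand,
$\varphi m=\Phi\varphi_{j-1}=a_{j-1}^{-1}\varphi'_{j-1}$, with $a_{j-1}$ as in
the preceding proof. Again $\eps(e)=1$. Since $G$ is reduced, $e$ is an
automorphism of the module $G$.

Let $T$ be the closed endomorphism $(y,z)\mapsto(ty,hy)$ of $F$. For $y\in G$
we have $T^j(y,0)=(0,ey)$, and $T^{j+1}=0$. Hence
$$
G[t]/t^{j+1}\lto F,\qquad t^ly\mapsto T^l(y,0),
$$
is an isomorphism of modules over $E'_j$. The operator induced on
$G[t]/t^{j+1}$ commutes with $t$, so it is an extension of $\delta$. Under this
isomorphism $q$ is the projection and $m$ is $(t,h)$. Thus the extension
matches $\gamma$.
\end{proof}

The extension just constructed depends on choices of cones. The following
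proposition says that the choices can be made coherently to the first order.

\begin{proposition}\label{transl}
Let $\gamma$ lie in a critical ball of level $c$, and let a deformation
$\delta$ of order $c$ match $\gamma$. Then there are extensions
$\delta+\delta^vt^c$ matching $\gamma+vt^c$, for all $v\in V$, such that the
class of $\delta^v-\delta^0$ is congruent to $\vartheta_v$ modulo $\rr^2$.
\end{proposition}
\begin{proof}
An arc in the given ball either has order at least $c$, or has order at most
$c-1$ while $f$ has order at least $2c$ on it. In both cases Lemma
\ref{nonzero} shows that $p_{c+1}$ and $\iota_{c+1}$ are nonzero for this arc.

By Lemma \ref{ext} we can fix an extension $\delta+\delta^*t^c$ matching
$\gamma$. Put $E'=E'_c$, and let $\sigma=\sigma'_c$ for this extension. The
inclusion of modules $s:G\to E'$ satisfies $Ds-sD=t\sigma$. Let $N$ be any
factorization. For a pair of maps $\varphi,h:E'\to N$, with $\varphi$ closed
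and odd, which satisfies (\ref{pair}), put
$$
\xi(\varphi,h)=\varphi s-h\sigma .
$$
This is a closed odd map $G\to N$. We have $\xi(bD-Db,bt)=bsD-Dbs$. So for a
closed even map $a$ and any even map $b$,
\begin{equation}\label{nat}
\xi(a\varphi+bD-Db,\;ah+bt)=a\,\xi(\varphi,h)\qquad\text{in cohomology.}
\end{equation}
Suppose that $N=G$ and that $\delta+\delta_ct^c$ is the extension built from
$(\varphi,h)$ in the proof of Lemma \ref{ext}. Expressing $D(y,0)$ through the
powers of $T$, we find $\varphi s=\sum_{l=1}^cht^{l-1}s\,\delta_l$. Therefore
\begin{equation}\label{coef}
\delta_c-\delta^*=e^{-1}\xi(\varphi,h),\qquad \eps(e)=1 .
\end{equation}

Now we treat all $v$ at once. In the category $\dt(f)$ put $p=p_c$ and
$\vartheta=(\vartheta_1,\dots,\vartheta_n):K\to K^n$, and consider
$$
U=E_c\oplus_{(\varphi_c,\,\vartheta p)}(K\oplus K^n),\qquad
C=K\oplus_\vartheta K^n .
$$
The object $E_{c+1}$ of the arc $\gamma+vt^c$ is
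$E^v=E_c\oplus_{\varphi_c+\vartheta_vp}K$. There are closed maps
\begin{align*}
\pi_v&:U\lto E^v, & (y,z_0,\dots,z_n)&\mapsto
\Bigl(y,\;z_0+\sum v_iz_i\Bigr),\\
\tau&:U\lto C, & (y,z_0,\dots,z_n)&\mapsto(py,\;z_1,\dots,z_n).
\end{align*}
Since $pt=0$, the map $M=(m,0):E_c\to U$ is closed. It satisfies $\pi_vM=m$ and
$\tau M=0$.

Apply $\Phi$, and let $\varphi$ represent $\Phi\varphi_c$. Identify the objects
$\Phi U$, $\Phi C$ and $\Phi E^v$ with
$$
E'\oplus_{(\varphi,\,\vartheta p)}(G\oplus G^n),\qquad
G\oplus_\vartheta G^n,\qquad E'\oplus_{\varphi+\vartheta_vp}G ,
$$
compatibly with inclusions and projections. Represent $\Phi M$ by $(t,h)$, and
write $\xi((\varphi,\vartheta p),h)=(\xi_0,\dots,\xi_n)$. The classes $\xi_i$
are odd, so they lie in $\rr$.

Represent $\Phi\pi_v$ as in (\ref{matrix}), with $w=\id$ and
$a=(a_0,\dots,a_n)$. The inclusion $G\to\Phi E^v$ is nonzero and annihilates
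$a-(1,v_1,\dots,v_n)$. Hence $\eps(a_0)=1$ and $\eps(a_i)=v_i$. The composition
with $(t,h)$ is the representative $(t,ah+bt)$ of $\Phi m$. We use this
representative in Lemma \ref{ext} and obtain an extension $\delta+\delta^vt^c$
matching $\gamma+vt^c$. By (\ref{nat}) and (\ref{coef}),
\begin{equation}\label{lin}
\delta^v-\delta^*\equiv\xi_0+\sum v_i\xi_i \mod\rr^2 .
\end{equation}

It remains to compute $\xi_1,\dots,\xi_n$. Represent $\Phi\tau$ as in
(\ref{matrix}), with $w=p$ and new maps $a,b$. The difference between $a$ and
the projection $G\oplus G^n\to G^n$ is annihilated by $G^n\to\Phi C$. So it
factors through $\vartheta$, and its entries lie in $\rr$. The composition
$\Phi(\tau M)=(0,ah+bt)$ is null-homotopic. Hence the closed map $ah+bt$ is
homotopic to $\vartheta\kappa$ for a closed odd map $\kappa:E'\to G$. By
(\ref{nat}),
$$
a\,(\xi_0,\dots,\xi_n)=\xi(\vartheta p,\;ah+bt)
=\vartheta-\vartheta\kappa\sigma
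$$
in cohomology. The class $\kappa\sigma$ lies in $\rr$, because
$\sigma p_{c+1}=0$ and $p_{c+1}\ne0$. Thus $\xi_i\equiv\vartheta_i\bmod\rr^2$
for $i\ge1$, and (\ref{lin}) gives the assertion.
\end{proof}

\section{Point-like objects and vanishing cycles}\label{three}

\subsection{Potentials}
Let $\Lambda$ be the exterior algebra on odd generators
$\theta_1,\dots,\theta_n$, and identify their span with $V$. The polyvector
fields of $\Lambda$ form the algebra $P=\CC[[y_1,\dots,y_n]]\otimes\Lambda$.
Here $y_i$ is even and is conjugate to $\theta_i$ under the odd Schouten
bracket $\{\,,\}$.

We use the formality theorem \cite{Ko} in the following form; for odd variables
see \cite[Appendix A]{CF} and \cite[Section 3]{Se2}. There is an
$L_\infty$-quasi-isomorphism $(U_1,U_2,\dots)$ from $P$ to the Hochschild
cochains of $\Lambda$, where $U_1$ is the Hochschild--Kostant--Rosenberg map.
If $z_i$ has degree $d_i$ in $y$, then the cochain $U_r(z_1,\dots,z_r)$ has
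\begin{equation}\label{arity}
2+\sum_{i=1}^r(d_i-2)
\end{equation}
arguments. Moreover, $U_2$ vanishes on pairs of vector fields
\cite[Section 7, P4]{Ko}.

An even element $\pi\in P$ of order at least three in $y$ with $\{\pi,\pi\}=0$
gives a minimal $\ZZ/2$-graded $A_\infty$-structure on $\Lambda$,
$$
\mu^\pi=\mu_2+\sum_{r\ge1}\frac{1}{r!}\,U_r(\pi,\dots,\pi),
$$
where $\mu_2$ is the exterior product. Every minimal $A_\infty$-structure with
this product is isomorphic to some $\mu^\pi$ (\cite[Section 3]{Se2},
\cite{Ef}). The tangent map
$$
U^\pi(z)=\sum_{r\ge0}\frac{1}{r!}\,U_{r+1}(z,\pi,\dots,\pi)
$$
is a quasi-isomorphism from $(P,\{\pi,-\})$ to the Hochschild complex of
$(\Lambda,\mu^\pi)$. By (\ref{arity}) the component of $U^\pi(z)$ without
arguments is $z(0,\theta)$. Finally, if $\pi_s$ moves by the Hamiltonian flow
of an odd element $h$, then $\mu^{\pi_s}$ moves by the gauge flow of the
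cochains $U^{\pi_s}(h)$.

\begin{definition}
A factorization $G$ is {\sf point-like} if $H(G,G)\cong\Lambda$. A
{\sf potential} of $G$ is an element $\pi$ as above together with an
$A_\infty$-quasi-isomorphism $(\Lambda,\mu^\pi)\to\End(G)$. The formal function
$g(y)=\pi(y,0)$ on $V$ is its {\sf body}.
\end{definition}

Every point-like object has a potential, by the minimal model theorem. A
potential identifies $H(G,G)$ with $\Lambda$ and $\rr/\rr^2$ with $V$.

For an odd element $\alpha\in t\Lambda[[t]]$ consider the image of $\pi$ under
the flow of $\alpha$,
$$
\pi^\alpha=\pi(y+\partial\alpha/\partial\theta,\;\theta)
=\pi^\alpha_0+\pi^\alpha_1+\pi^\alpha_2+\cdots ,
$$
where $\pi^\alpha_d$ has degree $d$ in $y$. The terms with $d\le2$ are
divisible by $t$. The part of $\alpha$ linear in $\theta$ is an arc
$\bar\alpha\in\L$. At $\theta=0$ the terms $\pi_0^\alpha$ and $\pi_1^\alpha$
become $g(\bar\alpha)$ and $dg(\bar\alpha)$. We regard
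$\pi^\alpha_1=\sum a_iy_i$ also as the derivation
$\sum a_i\,\partial/\partial\theta_i$. As in (\ref{taylor}), for odd
$w\in\Lambda[[t]]$,
\begin{equation}\label{taylor2}
\pi_0^{\alpha+t^cw}\equiv\pi_0^\alpha+t^c\pi^\alpha_1(w)\bmod t^{2c+1},\qquad
\pi_1^{\alpha+t^cw}\equiv\pi_1^\alpha\bmod t^{c+1}.
\end{equation}

Other sign conventions replace $\pi(y,\theta)$ by $\pm\pi(\pm y,\theta)$ in the
next statement. This plays no role in what follows.

\begin{proposition}\label{form}
Let $\pi$ be a potential of $G$. To every odd $\alpha\in t\Lambda[[t]]$ one can
assign an odd element $\delta(\alpha)\in t\End(G)[[t]]$ with the following
properties.
\begin{itemize}
\item[1)] If $\alpha'\equiv\alpha+wt^i\bmod t^{i+1}$ with $w\in\Lambda$, then
$\delta(\alpha')\equiv\delta(\alpha)+\tilde wt^i\bmod t^{i+1}$, where
$\tilde w$ is a closed representative of $w$.
\item[2)] Let $\pi_1^\alpha\equiv0\bmod t^c$ and $\pi_0^\alpha\equiv0\bmod t^j$
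with $j\le2c$. Then $\delta(\alpha)$ modulo $t^j$ is a deformation of order
$j$, and its obstruction is $[\pi_0^\alpha]_j$.
\end{itemize}
\end{proposition}
\begin{proof}
The series for $\mu^{\pi^\alpha}$ converges. Indeed, modulo a power of $t$ only
boundedly many factors of degree $d\le2$ occur, so by (\ref{arity}) each
component is a finite sum. It is a curved $A_\infty$-structure on
$\Lambda[[t]]$; let $\omega$ be its curvature.

Integrate the gauge flow along the path $\pi^{s\alpha}$, $0\le s\le1$. We get a
curved $A_\infty$-isomorphism from $\mu^{\pi^\alpha}$ to $\mu^\pi$, congruent to
the identity modulo $t$. Let $(\Psi_0,\Psi_1,\dots)$ be its composition with
the quasi-isomorphism to $\End(G)$, and put $\delta(\alpha)=\Psi_0$.

In the situation of 1) the cochains generating the flow change by
$t^iU^\pi(w)$ modulo $t^{i+1}$. The component of $U^\pi(w)$ without arguments
is $w$. This proves 1).

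The first equation of a curved $A_\infty$-morphism is
$(D+\Psi_0)^2-D^2=\Psi_1(\omega)$. So for 2) it suffices to prove that
$\omega\equiv\pi_0^\alpha\bmod t^{j+1}$. The difference $\omega-\pi_0^\alpha$
is a sum of terms $U_r(\pi^\alpha_{d_1},\dots,\pi^\alpha_{d_r})$ with $r\ge2$
and $\sum(d_i-2)=-2$. Suppose that some $d_i=0$. Then another $d_l$ is at most
$2$, and the term is divisible by $t^{j+1}$. Otherwise two of the $d_i$ are
equal to $1$. If $r=2$, the term vanishes. If $r\ge3$, then a third $d_l$ is at
most $2$, and the term is divisible by $t^{2c+1}$.
\end{proof}

Beyond order $2c$ the higher terms of the formality map can contribute to the
obstruction. This is why we work with critical balls only.

\subsection{Comparison of arcs}
We return to the situation of Section \ref{two}. Let $\pi$ be any potential of
$G=\Phi K$, and let $g$ be its body. After a linear change of the coordinates
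$x_i$ we may assume that $\vartheta_i\equiv\theta_i\bmod\rr^2$.

\begin{proposition}\label{compare}
The functions $\lambda f$ and $g$ are risometric, by a risometry that fixes the
zero arc. The function $g$ has an isolated critical point. Moreover, for every
critical ball $B'$ of $g$ of level $c$ there is an $\alpha$ with
$\bar\alpha\in B'$ such that
\begin{equation}\label{good}
\pi_1^\alpha\equiv0\bmod t^c,\qquad \pi_0^\alpha\equiv0\bmod t^{2c}.
\end{equation}
\end{proposition}
\begin{proof}
By induction on $c$ we attach to each critical ball $B=\gamma+t^cV[[t]]$ of $f$
an element $\alpha$ which satisfies (\ref{good}), and such that
$\delta(\alpha)$ matches $\gamma$ to order $c$. We then put
$B'=\bar\alpha+t^cV[[t]]$. By (\ref{good}) this is a critical ball of $g$. For
$c=1$ take $\alpha=0$.

Suppose that $\alpha$ has been attached to $B$. By (\ref{taylor2}) the
conditions (\ref{good}) depend only on $\alpha$ modulo $t^c$. So, by
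Proposition \ref{form}, the element $\delta(\alpha)$ remains a deformation of
order $2c$ when we change the coefficient of $t^i$ in $\alpha$ for $i\ge c$.
Such a change adds any prescribed class to the coefficient of $t^i$ in
$\delta(\alpha)$. Apply Proposition \ref{transl}, and then Lemma \ref{ext}
repeatedly. For every $v\in V$ we find $\alpha_v\equiv\alpha\bmod t^c$ such
that $\delta(\alpha_v)$ matches $\gamma+vt^c$ to order $2c$ and
$$
\alpha_v\equiv\alpha_0+w_vt^c\bmod t^{c+1},\qquad w_v\equiv v\bmod\rr^2 .
$$
Index the children of $B'$ starting from $\bar\alpha_0$, so that
$\bar\alpha_v\in B'_v$. We send $B_v$ to $B'_v$.

Let $\eta$ be the derivation $[\pi_1^{\alpha_0}]_c$ of $\Lambda$. By
(\ref{taylor2}), Proposition \ref{form} and Lemma \ref{obs},
\begin{equation}\label{key}
[\pi_0^{\alpha_0}]_{2c}+\eta(w_v)=[\pi_0^{\alpha_v}]_{2c}=\ell_B(v)\,e_v,
\qquad \eps(e_v)=\lambda .
\end{equation}
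Putting $\theta=0$, we get $\ell_{B'}=\lambda\ell_B$, where $\ell_{B'}$ is
formed with $g$. There are three cases.

a) The function $\ell_B$ is identically zero. Then (\ref{key}) shows that
$\eta(w_v)=0$ for all $v$. The $w_v$ generate the algebra $\Lambda$, so
$\eta=0$. Thus $\pi_1^{\alpha_v}\equiv0\bmod t^{c+1}$ and
$\pi_0^{\alpha_v}\equiv0\bmod t^{2c+1}$. Changing the coefficient of $t^{2c}$
in $\alpha_v$, we make $\delta(\alpha_v)$ match $\gamma+vt^c$ to order $2c+1$.
Apply Proposition \ref{form} with $c+1$ in place of $c$, and Lemma \ref{obs}.
They give
$$
[\pi_0^{\alpha_v}]_{2c+1}=[f(\gamma+vt^c)]_{2c+1}\,e'_v,\qquad
\eps(e'_v)=\lambda .
$$
If $B_v$ is critical, then $\alpha_v$ satisfies (\ref{good}) at level $c+1$,
and we attach it to $B_v$. If not, then $\ini(\lambda f)$ on $B_v$ and
$\ini g$ on $B'_v$ are constant and equal, and $B'_v$ is not critical. We then
map $B_v$ to $B'_v$ by a translation.

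b) The function $\ell_B$ is a nonzero constant. Then the initial terms are
constant and equal on $B$ and $B'$, and again we use a translation.

c) The function $\ell_B$ is not constant. For $y\in V[[t]]$ write
$$
t^{-2c}f(\gamma+t^cy)=\ell_B(y)+tR(y),
$$
where $R$ is a power series over $\O$ whose coefficients tend to zero. Choose
$v_0\in V$ on which the linear part of $\ell_B$ equals $1$. The map
$\chi(y)=y+tR(y)v_0$ is a bijection of $V[[t]]$ by the contraction principle.
It preserves initial terms of differences, and
$f(\gamma+t^cy)=t^{2c}\ell_B(\chi(y))$. There is a similar map $\chi'$ for
$\lambda^{-1}g(\bar\alpha_0+t^cy)$, with the same function $\ell_B$. We map $B$
to $B'$ by $\chi'^{-1}\chi$.

We have obtained a bijection between the critical balls of $f$ and those of
$g$. It matches their infinite chains, and both functions vanish on the
corresponding arcs. Together with the maps defined in a), b), c) this gives the
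required risometry.

Since $f$ has an isolated critical point, it has just one infinite chain, that
of the zero arc. So the zero arc is also the only arc on which $dg$ vanishes.
Hence the risometry fixes it, and the critical point of $g$ is isolated.
\end{proof}

\subsection{The image of the residue field}
So far $g$ has not been related to $f'$. We first remove the terms of $\pi$
that involve $\theta$. The use of the Koszul complex here follows \cite{Se2};
the new point is that the gauge transformations can be chosen to vanish at
$y=0$.

\begin{lemma}\label{body}
The object $G=\Phi K$ has a potential which is equal to its body.
\end{lemma}
\begin{proof}
Write $\pi=g+\pi^{(l)}+\cdots$, where $\pi^{(l)}$ has degree $l\ge2$ in
$\theta$ and the other terms have higher degree. The equation $\{\pi,\pi\}=0$
gives $\{g,\pi^{(l)}\}=0$. Up to sign, $\{g,-\}$ is the Koszul differential of
the partial derivatives of $g$. They form a regular sequence by Proposition
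\ref{compare}. Therefore
$$
\pi^{(l)}=\sum_i\frac{\partial g}{\partial y_i}\,
\frac{\partial h}{\partial\theta_i}
$$
for some $h$ of degree $l+1$ in $\theta$. We claim that $\beta=h(0,\theta)$ is
zero. We may assume that $n\ge3$.

Let $\gamma\ne0$ be an arc with $g(\gamma)=0$, and let
$\ini dg(\gamma)=\nu t^c$ with $\nu\in V^*$. The ball of level $c$ around
$\gamma$ is critical for $g$. Take $\alpha$ for this ball as in (\ref{good}).
By (\ref{taylor}) we have $\ini dg(\bar\alpha)=\nu t^c$ too. Differentiate
$\pi_0^\alpha=\pi(\partial\alpha/\partial\theta,\theta)$ with respect to
$\theta_i$. The terms coming from the first argument are products of
coefficients of $\pi_1^\alpha$ and second derivatives of $\alpha$, so they are
divisible by $t^{c+1}$. Hence
$$
\frac{\partial\pi}{\partial\theta_i}
(\partial\alpha/\partial\theta,\;\theta)\equiv0\bmod t^{c+1}
\qquad\text{for all }i .
$$
The components of degree $l-1$ in $\theta$ show that
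$\pi^{(l)}(\bar\alpha,\theta)\equiv0\bmod t^{c+1}$. The coefficient of $t^c$
here is the contraction of $\beta$ with $\nu$. So this contraction vanishes.

The covectors $\nu$ obtained in this way span a subspace of codimension at most
one. Indeed, suppose that in some linear coordinates they all lie in the span
of $dy_1,\dots,dy_{n-2}$. The $n-1$ functions
$g,\partial g/\partial y_1,\dots,\partial g/\partial y_{n-2}$ vanish on some
nonzero arc. For this arc $\nu$ would be zero, which is absurd. Thus $\beta$
lies in the exterior algebra of a line. It has degree at least three, so
$\beta=0$.

Consequently the flow of $h$ preserves the condition of having order at least
three in $y$. By (\ref{arity}) the cochains of the corresponding gauge flow
have no component without arguments. Their component with one argument is a
nilpotent derivation. So they integrate to an ordinary $A_\infty$-isomorphism.
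The flow of $\pm h$ therefore takes $\pi$ to another potential of $G$, with the
same body and with $\pi^{(l)}$ removed. We repeat this argument at most $n$
times.
\end{proof}

\begin{theorem}\label{point}
Let $f\in\m^3$, and let the Hessian of $f'$ have rank at most one. Let
$\Phi:\dt(f)\to\dt(f')$ be an exact equivalence. Then the Hessian of $f'$ is
zero, $f$ and $f'$ depend on the same number of variables, and $\Phi(k)$ is
isomorphic to $k$ or to $k[1]$.
\end{theorem}
\begin{proof}
Take the potential $\pi=g$ of Lemma \ref{body}. Every cocycle $z$ of the Koszul
complex $(P,\{g,-\})$ is a function of $y$ plus a coboundary. So $z(0,\theta)$
is a constant. By the properties of the tangent map $U^g$, the natural map from
the Hochschild cohomology of $\End(G)$ to $H(G,G)$ takes values in the scalars.

Let $x'_i$ be the variables of $f'$. They are closed central elements of
$\End(G)$, so they are Hochschild cocycles. Hence they act on $G$ in $\dt(f')$
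by scalars, and these scalars are zero because $x'_i$ acts nilpotently. It
follows that $G$ is a direct summand of its tensor product with the Koszul
complex of the $x'_i$. This tensor product represents $G\otimes k$, which is a
sum of copies of $k$ and $k[1]$.

If the Hessian of $f'$ is zero, then $H(k,k)$ is the exterior algebra with as
many generators as $f'$ has variables. If it has rank one, then $H(k,k)$ is the
tensor product of an exterior algebra and $\CC[c]/(c^2-1)$ with $c$ odd. In
both cases $k$ is indecomposable. So is $G$, and thus $G$ is isomorphic to $k$
or $k[1]$. Comparing $H(k,k)$ with $H(G,G)=\Lambda$ gives the other assertions.
\end{proof}

\begin{theorem}\label{main}
Let $f$ and $f'$ be complex power series in $n$ and $n'$ variables which vanish
at the origin and have isolated critical points there. Suppose that there is a
$\CC$-linear exact equivalence between the triangulated categories of
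singularities of the hypersurfaces $f=0$ and $f'=0$. Then $n\equiv n'\bmod2$,
and the residual parts $f_0$ and $f'_0$ depend on the same number of variables.
After a linear change of coordinates, $f'_0$ is risometric to a nonzero
constant multiple of $f_0$, by a risometry that fixes the zero arc. In
particular $Z_{f_0}=Z_{f'_0}$.
\end{theorem}
\begin{proof}
By Lemma \ref{square} we can add a square to both functions, and so assume that
the Hessian of $f$ has even rank. By Kn\"orrer periodicity we can then assume
that $f=f_0$ and that the Hessian of $f'$ has rank at most one. Theorem
\ref{point} shows that $f'=f'_0$ and that the numbers of variables agree. This
proves the assertions about $n$ and $n'$.

The same theorem shows that $G=\Phi K$ is also the image of the residue field
of $f'$ under a power of the shift functor. Fix a potential of $G$ with body
$g$. Apply Proposition \ref{compare} to $\Phi$ and to this power of the shift.
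After linear changes of coordinates, constant multiples of $f$ and of $f'$ are
both risometric to $g$, and hence to each other. The last assertion follows
from Proposition \ref{zeta}.
\end{proof}

\subsection{Some consequences}
A series with an isolated critical point is a polynomial in suitable
coordinates, so its Milnor fibre is defined.

\begin{corollary}\label{inv}
Under the hypotheses of Theorem \ref{main}, the series $f$ and $f'$ have the
same Milnor number. Their residual parts have the same multiplicity and
isomorphic tangent cones. If $n=n'$, then the monodromies of $f$ and $f'$ on
the complex vanishing cohomology are conjugate. In this case the Hodge numbers
$h^{p,q}$ of each generalized eigenspace agree, and so do the spectra.
\end{corollary}
\begin{proof}
A risometry that fixes the zero arc preserves $\gamma$ modulo $t^2$. So the
initial forms of $f_0$ and $f'_0$ are proportional.

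By \cite[Theorem 4.2.1]{DL1}, see also \cite{DL2}, the motivic zeta function
determines the class of the cohomology of the Milnor fibre in the Grothendieck
group of Hodge structures with an automorphism of finite order. For an isolated
singularity the reduced cohomology lies in one degree. Hence the zeta function
determines its dimension and the numbers $h^{p,q}$ of each eigenspace. The
weight filtration is the filtration of the nilpotent part of the monodromy
\cite{St}, so these numbers determine the Jordan blocks. This proves the
assertions for $f_0$ and $f'_0$. They pass to $f$ and $f'$ by the
Thom--Sebastiani theorem.
\end{proof}

\begin{corollary}
Let $X$ and $X'$ be complex quasi-projective varieties with only isolated
hypersurface singularities. An exact equivalence $\dsing{X}\simeq\dsing{X'}$
induces a bijection between their singular points, under which the conclusions
of Theorem \ref{main} and Corollary \ref{inv} hold.
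\end{corollary}
\begin{proof}
The idempotent completion of $\dsing{X}$ is the product of the categories of
singularities of the completed local rings at the singular points \cite{Or2}.
Each factor is generated by one indecomposable summand of $k$, so it is not a
product itself. Hence the equivalence matches the factors.
\end{proof}

The same argument applies to the category of B-branes of a Landau--Ginzburg
model with finitely many critical points, since it is the product of the
categories of singularities of the fibres \cite{Or}. Thus this triangulated
category determines the number of vanishing cycles of the superpotential at
each critical point.

\end{document}
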